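\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{\bf Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\bf Definition}
\newtheorem{notation}[theorem]{\bf Notation}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\tK}{\widetilde K}
\newcommand{\cO}{\mathcal O}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Log}{\operatorname{Log}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Cremer hedgehogs of rational maps are Lelek fans}
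\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the topology of Pérez-Marco's hedgehogs for all rational maps, and more generally for all maps with finitely many singular values. The irrational rotation number is arbitrary. At a Cremer point every hedgehog is a Lelek fan, whose arcs leave the fixed point in distinct directions and are permuted like the radii of the rotation. At a Siegel point every hedgehog is a closed disk or a hairy disk. We also describe the invariant compact subsets of a Cremer hedgehog.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Pérez-Marco discovered in \cite{PM} that an irrationally indifferent fixed point of a holomorphic map always lies in non-trivial invariant continua, even when it has no Siegel disk. These are the hedgehogs. For a general germ they can be very wild (see \cite{Bi,Cht}), but for polynomials and rational maps they are expected to have a simple shape. In the non-linearizable case the conjectural model is the Lelek fan, see \cite[\S1.4]{ABC} and the toy model in \cite{Bu}.

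Cheraghi \cite{Che} confirmed this for quadratic polynomials and for the maps of the Inou--Shishikura class \cite{IS}, when the rotation number has high type (see also \cite{SY} for the Siegel case). He conjectured the same picture for all rational maps and all rotation numbers. More recently, a priori bounds have been obtained for all neutral quadratic polynomials \cite{DL,DLL} and for polynomials of Zakeri type \cite{DLZ}. In the last article the shape of the hedgehog is again stated as a conjecture.

Here we establish this picture for Pérez-Marco's hedgehogs, with no condition on the degree, on the critical orbits or on the rotation number.

\begin{definition}[Finite type]
A holomorphic map $f$ from an open subset of $\Ch$ to $\Ch$ has \emph{finite type} if it is a covering over the complement of a finite set $S$.
\end{definition}

The terminology is that of \cite{E}. Rational maps have finite type, and so do entire and meromorphic functions with finitely many singular values. The class is stable under iteration, so what we say of fixed points applies to periodic points.

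\begin{definition}[Hedgehogs]\label{def:hh}
Let $f(z)=e^{2\pi i\alpha}z+\cO(z^2)$ with $\alpha$ real and irrational. A \emph{hedgehog} of $f$ is a compact connected set $K\subset\C$ with connected complement, such that $\{0\}\subsetneq K$, the map $f$ is defined and injective on a neighborhood of $K$, and $f(K)=K$.
\end{definition}

By \cite{PM}, every Jordan domain around $0$ near whose closure $f$ and $f^{-1}$ are univalent has a hedgehog in its closure that reaches its boundary.

\begin{notation}
For an upper semi-continuous function $R:\R/\Z\to[0,+\infty)$ we write
\[K_R=\{re^{2\pi it}\,;\,0\le r\le R(t)\}.\]
We call $R$ a \emph{comb function} if
\begin{itemize}
\item $\limsup_{s\to t^-}R(s)=\limsup_{s\to t^+}R(s)=R(t)$ for all $t$, and
\item the sets $\{R=0\}$ and $\{R>0\}$ are both dense.
\end{itemize}
\end{notation}

Subgraphs of comb functions are the hairy objects of Aarts and Oversteegen, whose topological type does not depend on $R$ (see \cite{AO,Cha}). For a comb function $R$, the set $K_R$ is the \emph{Lelek fan} and we call $K_{1+R}$ a \emph{hairy disk}.

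\begin{theorem}\label{thm:main}
Let $K$ be a hedgehog of a finite type map $f$. There is a homeomorphism $h:K\to K_R$ fixing $0$ such that, modulo $2\pi$,
\[\arg h(f(z))=\arg h(z)+2\pi\alpha\qquad\text{and}\qquad \arg h(z)-\arg z\underset{z\to0}{\longrightarrow}0.\]
Moreover:
\begin{itemize}
\item if $f$ is not linearizable at $0$, then $R$ is a comb function, so $K$ is a Lelek fan;
\item if $f$ is linearizable at $0$, then $R-1$ is zero or is a comb function, so $K$ is a closed Jordan domain or a hairy disk.
\end{itemize}
\end{theorem}

The preimages by $h$ of the radii of $K_R$ will be called \emph{hairs}, and we write $[0,z]$ for the arc from $0$ to $z$ in the hair of $z$.

\begin{theorem}\label{thm:dyn}
Assume in addition that $f$ is not linearizable at $0$.
\begin{itemize}
\item For $z\in K\setminus\{0\}$, the closure of the orbit of $z$ meets the hair of $z$ exactly along $[0,z]$. In particular every orbit in $K$ accumulates on $0$.
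\item The compact sets $X\subset K$ with $f(X)=X$ are totally ordered by inclusion. All of them are hedgehogs, except $\varnothing$ and $\{0\}$.
\end{itemize}
\end{theorem}

To our knowledge the description of $K$ is new even for quadratic polynomials, when $\alpha$ does not have high type. Some global hypothesis on $f$ is needed: the closed Siegel disk of \cite{Cht} is a hedgehog bounded by a pseudo-circle.

\begin{remark*}[What is not proved]
The conjectures in \cite{Che,DLZ} also concern the maximal, or \emph{mother}, hedgehog, which should contain a critical point. It is then not a hedgehog in the sense of Definition~\ref{def:hh}, and we do not treat it. Neither do we discuss the extension of $h$ to the plane.
\end{remark*}

\begin{remark*}[Method]
We regard the closest returns $f^{q_n}$ as vector fields, on domains bounded by Pérez-Marco's quasi-invariant curves \cite{PM2}. The hairs are the limits of their orthogonal trajectories. The key point is that the quotient of two consecutive vector fields behaves like a trigonometric polynomial of bounded degree (Proposition~\ref{prop:degree}). We get this by combining the Wiman--Valiron method \cite{Ha} with Fatou's argument that a petal attracts a singular value. No a priori bounds are used.

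The idea of describing the hedgehog by contracting changes of coordinates that nearly preserve vertical lines is taken from \cite{Che}. The way we order the hairs is inspired by the theory of entire functions of finite order \cite{RRRS,BJR}.
\end{remark*}

\section{Flat coordinates, rays and the construction of the hairs}\label{sec:grl}

In this section we state the main lemma and deduce both theorems from it. We fix $f$ and $K$ as in Theorem~\ref{thm:main}.

The construction depends on a large parameter $M$. The constants in $\cO(\cdot)$ are universal. The letters $C,C_0,C_1,\dots$ denote constants that depend only on the cardinality of $S$, and $C$ may change from line to line. We take $M$ large compared to all of them, and then only consider $n\ge n_0$, where $n_0$ depends on $M$, $f$ and $K$.

\subsection{Lifts}

Let $E(\zeta)=e^{2\pi i\zeta}$, $T(\zeta)=\zeta+1$ and $\tK=E^{-1}(K)$. Restrict $f$ to a simply connected neighborhood of $K$ on which it is finite and injective. Let $F$ be the lift by $E$ of this restriction such that $F(\zeta)-\zeta\to\alpha$ as $\Im\zeta\to+\infty$. It is injective and commutes with $T$.

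Let $p_n/q_n$ be the convergents of $\alpha=[a_0;a_1,\dots]$ and let $\beta_n=(-1)^n(q_n\alpha-p_n)>0$. We recall that
\[q_{n+1}=a_{n+1}q_n+q_{n-1},\qquad \beta_{n-1}=a_{n+1}\beta_n+\beta_{n+1},\qquad q_{n+1}\beta_n\le1.\]
The points $j\alpha$, $0\le j<q_{n+1}$, cut $\R/\Z$ into arcs of length between $\beta_n$ and $2\beta_n$. We set
\[F_n=\big(T^{-p_n}\circ F^{q_n}\big)^{(-1)^n},\qquad V_n=\frac{F_n-F_n^{-1}}2 .\]
The function $V_n$ is $1$-periodic and tends to $\beta_n$ at $+i\infty$. We use the symmetric difference because it gives errors of second order, see \eqref{eq:second}.

\subsection{Flat coordinates}

The next statement does not use that $f$ has finite type. It is an elaboration of \cite{PM2}, and we prove it in Appendix~\ref{app}.

\begin{proposition}\label{prop:flat}
For $n\ge n_0$ there are two Jordan domains containing $K$, whose preimages $\Omega_n\subset\Omega_n'$ by $E$ have the following properties.
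\begin{enumerate}
\item\label{f1} Both sequences decrease and $\bigcap\overline{\Omega_n'}=\tK$. The maps $F^j$, $|j|\le q_{n+1}$, are defined and injective near $\overline{\Omega'_n}$.
\item\label{f2} On $\Omega_n'$ the function $V_n$ has no zero, $V_n'=\cO(1/M)$ and
\[F_n^{\pm1}-\id=\pm V_n\cdot(1+\cO(1/M)).\]
\item\label{f3} On $\Omega_n'$ we have $|F_{n+1}^{\pm1}-\id|\le\lambda_n|V_n|$, for numbers $\lambda_n\le1.1$ such that $\lambda_n\lambda_{n+1}\le9/16$.
\item\label{f4} On $\Omega_n'$ we have $|F^j-\id-k|\ge|V_n|/10$ for $0<j<q_{n+1}$ and $k\in\Z$.
\item\label{f5} Let $W_n$ be the primitive of $1/V_n$ such that $W_n(\zeta)-\zeta/\beta_n\to0$ at $+i\infty$. It maps $\Omega_n$ and $\Omega_n'$ conformally onto the regions $H_n$ and $H_n'$ above two periodic graphs of slope at most $1/100$. The set $W_n(\tK)$ lies at least $0.9M$ above $\partial H_n$, which lies at least $0.9M$ above $\partial H_n'$.
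\end{enumerate}
\end{proposition}

Note that $W_n\circ T=W_n+1/\beta_n$. By (\ref{f2}), the derivative of $W_n^{-1}$ is constant up to a factor $1+\cO(1/M)$ on any disk of radius $3$ in $H'_n$. So in the coordinate $w=W_n(\zeta)$, at distance at least $3$ from $\partial H_n'$,
\begin{equation}\label{eq:moves}
F_n^{\pm1}\text{ reads }w\mapsto w\pm1+\cO(1/M),\qquad F_{n+1}^{\pm1}\text{ moves points by at most }1.2.
\end{equation}

Write $d_n(\zeta,\zeta')=|W_n(\zeta)-W_n(\zeta')|$. For $m\ge n$ the derivative of $W_n\circ W_m^{-1}$ is $V_m/V_n$, of modulus at most $\lambda_n\cdots\lambda_{m-1}\le2(3/4)^{m-n}$. Two points of $H_m$ are joined in $H_m$ by a path of length at most twice their distance. Hence
\begin{equation}\label{eq:contr}
d_n\le4(3/4)^{m-n}d_m\quad\text{on }\Omega_m.
\end{equation}
Also $\sup_{\Omega_m'}|V_m|\to0$. So the Lipschitz constant of $W_m^{-1}$ on $H_m$ tends to $0$, and we recover Pérez-Marco's theorem that $f^{\pm q_m}\to\id$ uniformly on $K$. In particular the forward orbit and the full orbit of $z\in K$ have the same closure, which we denote by $X(z)$.

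\subsection{Rays and the main lemma}

The \emph{$n$-ray} of $\zeta\in\Omega_n$ is the curve
\[t\mapsto W_n^{-1}(W_n(\zeta)+it),\qquad t\ge0.\]
It is a trajectory of $iV_n$. It stays in $\Omega_n$ and tends to $+i\infty$, and its real part tends to
\[\theta_n(\zeta)=\beta_n\Re W_n(\zeta).\]
We measure the distance from $\zeta'$ to this ray by
\[\delta_n(\zeta',\zeta)=\dist\big(W_n(\zeta')-W_n(\zeta),\ i[0,+\infty)\big).\]
This function is not symmetric, but it satisfies
\[\delta_n(\zeta'',\zeta)\le\delta_n(\zeta'',\zeta')+\delta_n(\zeta',\zeta),\qquad d_n(\zeta,\zeta')=\max\big(\delta_n(\zeta,\zeta'),\delta_n(\zeta',\zeta)\big).\]

Section~\ref{sec:proof} is devoted to the following statement.

\begin{lemma}[Main lemma: rays of consecutive levels]\label{lem:main}
There is a constant $C_0$ such that, for $M$ large enough and $n\ge n_0$:
\begin{enumerate}
\item\label{m1} If $\zeta\in\Omega_{n+1}$ and $\zeta'$ is on the $(n+1)$-ray of $\zeta$, then $\delta_n(\zeta',\zeta)\le C_0$.
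\item\label{m2} If $\zeta\in\tK$, $\delta_n(\zeta',\zeta)\le M/30$ and $|j|\le q_{n+1}$, then $F^j(\zeta')\in\Omega_n$, and the values of $W_n\circ F^j-W_n$ at $\zeta$ and $\zeta'$ differ by at most $1$.
\item\label{m3} If $\zeta\in\tK$, $\zeta'$ is on the $(n+1)$-ray of $\zeta$ and $d_n(\zeta,\zeta')\ge2$, then
\[\delta_n\big(F_{n+1}^k(\zeta'),\zeta'\big)\le C_0\quad\text{for }|k|\le a_{n+2}.\]
\end{enumerate}
\end{lemma}

Letting $\zeta'$ tend to $+i\infty$ in (\ref{m1}) we get
\begin{equation}\label{eq:angle}
|\theta_{n+1}-\theta_n|\le C_0\beta_n\quad\text{on }\Omega_{n+1}.
\end{equation}
So $\theta_n$ converges uniformly on $\tK$ to a continuous function $\theta$, and
\begin{equation}\label{eq:angle2}
|\theta-\theta_n|\le4C_0\beta_n.
\end{equation}
It follows that $\theta\circ T=\theta+1$ and that $\theta(\zeta)-\Re\zeta\to0$ at $+i\infty$. Letting $\zeta'$ tend to $+i\infty$ in (\ref{m2}) we get $|\theta_n\circ F-\theta_n-\alpha|\le\beta_n$ on $\tK$, whence
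\[\theta\circ F=\theta+\alpha.\]
We also write $\theta$ for the induced map $K\setminus\{0\}\to\R/\Z$.

\subsection{Straightening the hedgehog}\label{sub:straight}

\begin{lemma}\label{lem:descent}
Let $C_1=16C_0$. For $m\ge n$ and $\zeta,\zeta'\in\Omega_m$,
\[\delta_n(\zeta',\zeta)\le C_1+4(3/4)^{m-n}\delta_m(\zeta',\zeta).\]
\end{lemma}

\begin{proof}
Choose $\zeta_m$ on the $m$-ray of $\zeta$ with $d_m(\zeta_m,\zeta')=\delta_m(\zeta',\zeta)$. For $k=m-1,\dots,n$, Lemma~\ref{lem:main}(\ref{m1}) gives $\zeta_k$ on the $k$-ray of $\zeta$ with $d_k(\zeta_k,\zeta_{k+1})\le C_0$. Now bound $d_n(\zeta_n,\zeta')$ by \eqref{eq:contr}.
\end{proof}

For $\zeta,\zeta'\in\tK$ we write $\zeta'\preceq\zeta$ if $\delta_n(\zeta',\zeta)\le C_1$ for all $n\ge n_0$. This is a closed relation. By Lemma~\ref{lem:descent} it holds as soon as $\delta_n(\zeta',\zeta)$ is bounded along a subsequence. So it is transitive, and it is antisymmetric by \eqref{eq:contr}.

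\begin{lemma}\label{lem:comparable}
Two points of $\tK$ are comparable if and only if they have the same image by $\theta$.
\end{lemma}

\begin{proof}
If they are comparable, their images by $\theta_n$ differ by at most $C_1\beta_n$. Conversely, if $\theta(\zeta)=\theta(\zeta')$ then $|\Re W_n(\zeta)-\Re W_n(\zeta')|\le8C_0$ by \eqref{eq:angle2}. So one of $\delta_n(\zeta,\zeta')$ and $\delta_n(\zeta',\zeta)$ is at most $8C_0$ for infinitely many $n$.
\end{proof}

On $K$, we write $z'\preceq z$ if $z'=0$ or if the two points have lifts with $\zeta'\preceq\zeta$. This order is still closed. Indeed, if $\zeta'$ stays in a compact set and $\delta_{n_0}(\zeta',\zeta)\le C_1$, then $\zeta$ stays in a compact set. Thus
\[[0,z]:=\{z'\in K\,;\,z'\preceq z\}\]
is compact, and it is totally ordered by Lemma~\ref{lem:comparable}.

\begin{lemma}\label{lem:conn}
The set $[0,z]$ is connected and depends continuously on $z$ in the Hausdorff topology.
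\end{lemma}

\begin{proof}
First note that a continuum $Y\subset[0,z]$ containing $0$ and $z$ is equal to $[0,z]$. Indeed a missing point $z'$ would split $Y$ into the disjoint non-empty closed sets of points below and above $z'$.

Let $z=E(\zeta)$ and let $Y_m$ be the image by $E$ of the $m$-ray of $\zeta$, together with $0$. A Hausdorff limit $Y$ of the $Y_m$ is a subcontinuum of $K$ containing $0$ and $z$. By Lemma~\ref{lem:descent}, the points $\zeta'$ of the $m$-ray satisfy $\delta_n(\zeta',\zeta)\le C_1$ for $n_0\le n\le m$. In particular their real parts are bounded, and we can pass to the limit: $Y\subset[0,z]$. So $[0,z]=Y$ is connected.

If $z_k\to z$, any Hausdorff limit of $[0,z_k]$ is a continuum containing $0$ and $z$. It lies in $[0,z]$ because the order is closed, so it is equal to $[0,z]$.
\end{proof}

Let $(g_k)_{k\ge1}$ be a dense sequence of continuous functions $K\to[0,1]$ and set
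\[\ell(z)=\sum_k2^{-k}\Big(\max_{[0,z]}g_k-g_k(0)\Big),\qquad h(z)=\ell(z)e^{2\pi i\theta(z)},\qquad h(0)=0.\]
The function $\ell$ is continuous and strictly increasing for $\preceq$. So $h$ is continuous, and it is injective by Lemma~\ref{lem:comparable}. By Lemma~\ref{lem:conn} it maps $[0,z]$ onto the segment from $0$ to $h(z)$. Hence $h$ is a homeomorphism onto a compact star-shaped set $K_R$. The two formulas for $\arg h$ in Theorem~\ref{thm:main} are the properties of $\theta$ obtained above. In particular $f$ maps hairs onto hairs and preserves $\preceq$.

If $z\ne0$ is the tip of the hair of angle $t$, the points $f^{\pm q_n}(z)$ tend to $z$ and have angles $t+\beta_n$ and $t-\beta_n$. As $R$ is upper semi-continuous, we get for all $t$
\begin{equation}\label{eq:limsup}
\limsup_{s\to t^-}R(s)=\limsup_{s\to t^+}R(s)=R(t).
\end{equation}

\subsection{The non-linearizable case of Theorem~\ref{thm:main}}

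The set $\{R>0\}$ is non-empty and invariant under $t\mapsto t+\alpha$, so it is dense.

Suppose that a closed set $\{R\ge\eps\}$ contains an interval. Finitely many translates of this interval by multiples of $\alpha$ cover the circle. The corresponding images of the compact set $\{\ell\ge\eps\}$ avoid $0$, so $\inf R>0$. By invariance of domain, $K$ is then a neighborhood of $0$. The iterates of $f$ are bounded there, so $f$ is linearizable, a contradiction.

By Baire's theorem $\{R=0\}$ is dense. With \eqref{eq:limsup}, this proves that $R$ is a comb function. \qed

\subsection{Orbits along a hair}

\begin{lemma}\label{lem:overtake}
If $0\ne z'\prec z$ then $z\notin X(z')$.
\end{lemma}

\begin{proof}
Take lifts $\zeta'\prec\zeta$. By \eqref{eq:contr} we have $d_n(\zeta,\zeta')\to\infty$, so $\delta_n(\zeta,\zeta')\to\infty$. Fix a large $n$. We claim that
\begin{equation}\label{eq:claim}
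\delta_n(G(\zeta'),\zeta')\le C\quad\text{if }G=F_{n+1}^{k_{n+1}}\circ\dots\circ F_m^{k_m}\text{ with }|k_l|\le a_{l+1}.
\end{equation}

Set $\zeta_m=\zeta'$, $\zeta_l=F_{l+1}^{k_{l+1}}(\zeta_{l+1})$ and $D_l=\delta_l(\zeta_l,\zeta')$, so that $D_m=0$. Assume $D_{l+1}\le M/40$. Choose $\xi'$ on the $(l+1)$-ray of $\zeta$, then $\xi$ on the $(l+1)$-ray of $\xi'$, such that
\[d_{l+1}(\xi',\zeta')\le C_1,\qquad d_{l+1}(\xi,\zeta_{l+1})\le D_{l+1}+C_1.\]
Let $\xi^*=F_{l+1}^{k_{l+1}}(\xi)$. We use the three items of Lemma~\ref{lem:main}.
\begin{itemize}
\item By (\ref{m1}) and \eqref{eq:contr}, $\delta_l(\xi,\zeta')\le C$. Since $\delta_l(\zeta,\zeta')$ is large, this implies $d_l(\zeta,\xi)\ge2$.
\item By (\ref{m3}), $\delta_l(\xi^*,\xi)\le C_0$.
\item By (\ref{m2}) at level $l+1$, $d_{l+1}(\xi^*,\zeta_l)\le D_{l+1}+C_1+1$. The corresponding segment lies in $H_{l+1}$, so $d_l(\xi^*,\zeta_l)\le\lambda_l(D_{l+1}+C_1+1)$.
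\end{itemize}
Adding up, $D_l\le\lambda_lD_{l+1}+C$. Since $\lambda_l\cdots\lambda_{l+k-1}\le2(3/4)^k$, we get by downward induction $D_l\le8C\le M/40$. This proves \eqref{eq:claim}.

Suppose now that $f^{j}(z')\to z$ along a sequence of integers $j\ge0$. By successive divisions, write
\[j=r+\sum_{l>n}k_lq_l,\qquad 0\le k_l\le a_{l+1},\quad 0\le r<q_{n+1}.\]
We may assume that $r$ is constant. The map $f^{j-r}$ has a lift $G$ as in \eqref{eq:claim}, which shifts $\theta$ by at most $\sum_{l>n}a_{l+1}\beta_l\le2\beta_n$. So along a subsequence $G(\zeta')$ tends to $\zeta^*=T^k F^{-r}(\zeta)$, for an integer $k$ with $|k-r\alpha|\le2\beta_n$.

The integers $rp_n-kq_n$ and $rp_{n+1}-kq_{n+1}$ have modulus at most $3$. Hence $T^kF^{-r}=F_n^aF_{n+1}^b$ with $|a|,|b|\le3$, and $d_n(\zeta,\zeta^*)\le12$ by \eqref{eq:moves}. Then \eqref{eq:claim} gives $\delta_n(\zeta,\zeta')\le C$, which is false for large $n$.
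\end{proof}

\begin{lemma}\label{lem:rec}
Let $\zeta'\in\partial\tK$ and $z\in K\setminus\{0\}$. Assume that $\delta_n(\zeta',\zeta_n)$ is bounded along a sequence of levels $n$, where $E(\zeta_n)$ is in the full orbit of $z$. Then $E(\zeta')\in X(z)$.
\end{lemma}

\begin{proof}
By \eqref{eq:moves}, the broken line $\Lambda_n$ through the points $W_n(F_n^k(\zeta_n))$, $k\in\Z$, is a graph over $\R$ of slope $\cO(1/M)$. It is contained in $H_n$. If $W_n(\zeta')$ is not above $\Lambda_n$, then $d_n(\zeta',\zeta_n)$ is bounded. If it is above, then the segment from $\zeta'$ to the nearest point of $\partial\Omega_n$ crosses $W_n^{-1}(\Lambda_n)$. The length of this segment tends to $0$ because $\zeta'\in\partial\tK$. In both cases we conclude from the fact that the Lipschitz constant of $W_n^{-1}$ tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
Here $K$ has empty interior. So Lemma~\ref{lem:rec} gives $[0,z]\subset X(z)$, and Lemma~\ref{lem:overtake} completes the first item. It follows that every invariant compact set $X\subset K$ is a union of arcs $[0,z]$, hence is connected. Its complement contains the dense connected set $\C\setminus K$, hence is connected.

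To see that these sets are nested, it is enough to show that for $z=E(\zeta)$ and $z'=E(\zeta')$ in $K$, either $z'\in X(z)$ or $z\in X(z')$. For each $n$ choose $G=T^kF^j$, with $0\le j<q_{n+1}$, such that $|\theta(G(\zeta))-\theta(\zeta')|\le\beta_n$. By \eqref{eq:angle2}, either $\delta_n(\zeta',G(\zeta))\le C$ or $\delta_n(G(\zeta),\zeta')\le C$. In the second case Lemma~\ref{lem:main}(\ref{m2}) gives $\delta_n(\zeta,G^{-1}(\zeta'))\le C+1$. One of the two cases occurs for infinitely many $n$, and Lemma~\ref{lem:rec} applies.
\end{proof}

\subsection{The linearizable case of Theorem~\ref{thm:main}}

The set $K$ meets every small invariant curve around $0$, so it contains a neighborhood of $0$. By invariance of domain, $h$ maps the interior $D$ of $K$ onto $\{re^{2\pi it}\,;\,r<R_0(t)\}$, where $R_0>0$ is the lower semi-continuous envelope of $R$. So $D$ is a simply connected invariant domain, on which $f$ is conformally conjugate to a rotation.

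On a given hair, let $z'$ be the first point that is not in $D$. We claim that no point $z\succ z'$ belongs to $\overline D$. The arc $[0,z']$ meets every invariant circle of $D$, so the closure of the union of the arcs $[0,f^j(z')]$ contains $\overline D$. If $z\in\overline D$ then, as the order is closed, there is $z^*\in X(z')$ with $z^*\succeq z\succ z'$. This contradicts Lemma~\ref{lem:overtake}.

Thus the graph of $R_0$ is the compact set $h(\partial D)$, and $R_0$ is continuous. Dividing $h$ by $R_0\circ\theta$ we may assume $R_0=1$, and \eqref{eq:limsup} still holds. The closed sets $\{R\ge1+\eps\}$ have empty interior, so $\{R=1\}$ is dense. The set $\{R>1\}$ is invariant under $t\mapsto t+\alpha$, so it is empty or dense. \qed

\section{Proof of the main lemma}\label{sec:proof}

Throughout this section we fix $n\ge n_0$ and a point $\zeta\in\Omega_n$. We set $w_0=W_n(\zeta)$ and $y_0=M/5$.

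\subsection{Gluing}

We first turn $F_n$ into an exact translation, by the construction of Douady, Ghys and Yoccoz \cite{Y2}. The new coordinate is written $u=x+iy$. We use the quarter plane and the two half strips
\[Q=\{y>|x|\},\quad \Sigma=\Big\{|x|\le\frac{y_0}4,\ y\ge\frac{y_0}2\Big\},\quad \Sigma'=\Big\{|x|\le\frac{y_0}8,\ y\ge\frac{3y_0}4\Big\}.\]

\begin{lemma}\label{lem:glue}
There is a univalent map $\Psi:Q\to\Omega_n'$ such that $\Psi(iy_0)=\zeta$, $\Psi(u+1)=F_n(\Psi(u))$ whenever $u,u+1\in Q$, and $(W_n\circ\Psi)'=1+\cO(1/M)$.
\end{lemma}

\begin{proof}
Let $\hat F=W_n\circ F_n\circ W_n^{-1}$. By \eqref{eq:moves} and Cauchy's estimate, $\hat F-\id-1$ and $\hat F'-1$ are $\cO(1/M)$ at distance at least $4$ from $\partial H_n'$. Glue by $\hat F$ the two sides of the strip between the half line $w_0+i(-0.6M,+\infty)$ and its image, and uniformize the resulting cylinder. This gives a solution of $L\circ\hat F=L+1$, which extends univalently along the orbits that cross the strip (see \cite{Y2} or \cite[\S2.2]{ABC}). Orbits have slope $\cO(1/M)$, so $L$ is defined on the cone
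\[\mathcal C=\big\{w\,;\,\Im(w-w_0)>|\Re(w-w_0)|/10-M/2\big\}.\]
On $\mathcal C+iM/4$, Koebe's theorem and $L\circ\hat F-L=1$ give $L'=1+\cO(1/M)$. With the normalization $L(w_0)=iy_0$, the image of this smaller cone contains $Q$. Take $\Psi=(L\circ W_n)^{-1}$.
\end{proof}

By \eqref{eq:moves} we can write, on $Q+3i$,
\[F_{n+1}^{\pm1}(\Psi(u))=\Psi(u\pm\phi_\pm(u)),\qquad|\phi_\pm|\le2.\]
Since $F_{n+1}$ commutes with $F_n$, the functions $\phi_\pm$ extend to bounded $1$-periodic functions on $\{y>4\}$. So $\phi_\pm'=\cO(e^{-2\pi y})$ for $y\ge5$. The identity $\phi_-(u)=\phi_+(u-\phi_-(u))$ then gives
\begin{equation}\label{eq:pm}
\phi_-=\phi_+\cdot(1+\cO(e^{-2\pi y}))\quad\text{on }\Sigma.
\end{equation}
One of $F_{n+1}^{\pm1}$ is a lift of the forward iterate $f^{q_{n+1}}$. We denote by $\phi$ the corresponding function $\phi_\pm$.

\subsection{Second order estimates and proof of Lemma~\ref{lem:main}(\ref{m2})}

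Let $A=F^j\circ\Psi$ with $|j|\le q_{n+1}$. For $u\in\Sigma$ this map is univalent on $B(u,y/3)$. By Koebe's theorem there is $b=\cO(1/y)$ such that
\[A'(u+v)=A'(u)\big(1+bv+\cO(y^{-2})\big)\quad\text{for }|v|\le2.\]
Integrate over $[-1,1]$. For $j=0$, integrate also from $-\phi_-(u)$ to $\phi_+(u)$ and use \eqref{eq:pm}. We obtain, provided $A(u)\in\Omega_n'$,
\begin{equation}\label{eq:second}
V_n\circ A=A'\cdot(1+\cO(y^{-2})),\qquad V_{n+1}\circ\Psi=\phi\,\Psi'\cdot(1+\cO(y^{-2})).
\end{equation}

The first formula says that $(W_n\circ A)'=1+\cO(y^{-2})$. Assume $A(iy_0)\in\Omega_n$, and integrate it from $iy_0$, first horizontally and then vertically. By Proposition~\ref{prop:flat}(\ref{f5}) the image path never comes near $\partial H_n'$. Hence
\begin{equation}\label{eq:transl}
W_n(A(u))=W_n(A(iy_0))+u-iy_0+\cO(1/M)\quad\text{on }\Sigma.
\end{equation}
In the situation of Lemma~\ref{lem:main}(\ref{m2}), the case $A=\Psi$ shows that $\zeta'\in\Psi(\Sigma)$. Comparing it with the case $A=F^j\circ\Psi$, where $A(iy_0)\in\tK$, proves that item. \qed

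\subsection{Counting petals}

This is the only place where we use that $f$ has finite type. The vector field $e^{-v}\,\partial/\partial v$ has an attracting sector along each line $\Im v\in2\pi\Z$. We show that an iterate which imitates it needs one singular value for each sector.

\begin{lemma}\label{lem:petals}
Let $s\ge0$. There is no sequence of data $(f,q,\eta,r,\psi)$, with $\eta>0$, $\eta\to0$ and $r\to+\infty$, such that
\begin{enumerate}
\item $f$ has finite type with $\#S\le s$, and $\psi:B=B(0,r)\to\C$ is univalent;
\item\label{p2} $f^j(\psi(B))\cap\psi(B)=\varnothing$ for $0<j<q$;
\item $\psi^{-1}\circ f^q\circ\psi(v)=v+\eta\,(e^{-v}+o(1))$, locally uniformly in $v\in\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $l=0,\dots,s$ and $\Re w>0$ let $P_l(w)=\Log w+2\pi il$. In the coordinate $w$ given by $\psi\circ P_l$, the map $f^q$ reads $\gamma_l(w)=w+\eta(1+o(1))$. Let $k=\lceil2/\eta\rceil$. Then $\gamma_l^j(w)=w+j\eta+o(1)$ for $0\le j\le k$, locally uniformly in $w$. Set $U=B(2,3/2)$ and $U_l=\psi(P_l(U))$.

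We claim that, far enough in the sequence, $U_l$ contains a point $f^j(b)$ with $b\in S$ and $0\le j<kq$. If not, then along a subsequence all inverse branches of $f^{kq}$ are defined on $U_l$. Take the one that agrees with $\gamma_l^{-k}$ near the point $w=3$, and consider
\[A=\frac{f^{-kq}\circ\psi\circ P_l-\psi(0)}{\psi'(0)}:U\to\Ch.\]
This map is injective. Since $r\to+\infty$, Koebe's theorem shows that $(\psi-\psi(0))/\psi'(0)$ tends to the identity. So $A$ tends to $\Log(w-2)+2\pi il$ on $B(3,1/4)$. By injectivity, the maps $A$ omit a fixed disk on $U\setminus\overline B(3,1/8)$, so they form a normal family there. A limit is meromorphic near $w=2$ and has derivative $1/(w-2)$. This is impossible, and the claim follows.

There are $s+1$ values of $l$. So $f^j(b)\in U_l$ and $f^{j'}(b)\in U_{l'}$ for some $b\in S$, $l\ne l'$ and $j\le j'<kq$. Write $j'-j=k'q+j''$ with $0\le j''<q$. As $k'<k$, the point $f^{j+k'q}(b)$ lies in $\psi(P_l(\gamma_l^{k'}(U)))\subset\psi(B)$. Its image by $f^{j''}$ lies in $U_{l'}\subset\psi(B)$, so $j''=0$ by (\ref{p2}). But $\psi$ is injective, and the images of $P_l$ and $P_{l'}$ are disjoint.
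\end{proof}

For $y>4$ let
\[\sigma(y)=\log\max_{\Im u=y}|\phi(u)|.\]
This function is convex, non-increasing and at most $\log2$.

\begin{proposition}\label{prop:degree}
There is an integer $N\geq1$, depending only on $\#S$, such that $\sigma$ is $2\pi N$-Lipschitz on $[10,+\infty)$.
\end{proposition}

\begin{proof}
Let $-\nu(y)$ be the right derivative of $\sigma$. The function $\nu$ is non-increasing, so it is enough to bound $\nu(10)$. Suppose that $\eps=1/\nu(10)$ tends to $0$ along a sequence of such constructions, with $\#S$ bounded.

The function $1/\nu$ is non-decreasing on $[7,10]$, with values in $(0,\eps]$. By the Hardy--Littlewood maximal inequality there is $y_1\in[8,9]$ such that
\[|1/\nu(y)-1/\nu(y_1)|\le100\,\eps\,|y-y_1|\quad\text{for }y\in[7,10].\]
Put $\nu_1=\nu(y_1)$, which tends to $+\infty$. We get $\sigma(y_1+t/\nu_1)=\sigma(y_1)-t+o(1)$, locally uniformly in $t\in\R$. By convexity $\sigma(y_1)\le\log2-\nu_1$, so $\eta:=\nu_1e^{\sigma(y_1)}\to0$.

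Let $u_1$ be a point where the maximum $\sigma(y_1)$ is attained, with $|\Re u_1|\le1/2$. The function $e^v\phi(u_1+iv/\nu_1)/\phi(u_1)$ is equal to $1$ at $v=0$, and its modulus is at most $1+o(1)$ on compact sets. By the maximum principle it tends to $1$. In the coordinate $v$, the maps $u\mapsto u\pm\phi(u)$ thus read $v\mapsto v+\eta'(e^{-v}+o(1))$ with $|\eta'|=\eta$. For the sign that corresponds to $f^{q_{n+1}}$, we make $\eta'$ positive by a bounded imaginary translation of $v$.

Let $\psi$ be the restriction of $E\circ\Psi$ to $B(u_1,1/100)$, written in this coordinate. It is injective because $W_n\circ T=W_n+1/\beta_n$. For $u,u'$ in this disk we have $|\Psi(u')-\Psi(u)|\le|V_n(\Psi(u))|/40$. So Proposition~\ref{prop:flat}(\ref{f4}) gives condition (\ref{p2}) of Lemma~\ref{lem:petals} with $q=q_{n+1}$. We have contradicted that lemma.
\end{proof}

\subsection{Dominant terms}

Expand $\phi(u)=\sum_{k\ge0}c_kE(u)^k$. Letting $y\to+\infty$ in \eqref{eq:second} we find $c_0=\beta_{n+1}/\beta_n>0$. Let $I_k$ be the set of $y\ge y_0/2$ such that
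\[\sum_{j\ne k}|c_j|e^{-2\pi jy}\le\frac1{10}|c_k|e^{-2\pi ky}.\]
By convexity $I_k$ is an interval, possibly empty. We have $I_0=[y_*,+\infty)$ for some $y_*\ge y_0/2$.

\begin{lemma}\label{lem:dom}
The complement of $I_0\cup\dots\cup I_N$ in $[y_0/2,+\infty)$ has length at most $C$. Moreover,
\begin{equation}\label{eq:decay}
\sigma(y'')-\sigma(y')\ge y'-y''-C\quad\text{for }y_0/2\le y''\le y'\le y_*+1.
\end{equation}
\end{lemma}

\begin{proof}
At height $10+t$, the sum of all the terms $|c_j|e^{-2\pi jy}$ is at least $e^{\sigma(10)-2\pi Nt}$, by Proposition~\ref{prop:degree}. By Cauchy's estimate at height $10$, the terms with $j>N$ add up to at most $2e^{\sigma(10)-2\pi(N+1)t}$. Since $M$ is large, this is less than $1/100$ of the total. Two non-zero terms are within a factor $100N$ of each other only on an interval of length at most $\log(100N)/\pi$. Outside at most $N^2$ such intervals, one of the first $N+1$ terms dominates as required.

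On $I_k$ the function $\sigma(y)+2\pi ky$ varies by less than $1$. As $\sigma$ is non-increasing, \eqref{eq:decay} follows.
\end{proof}

By \eqref{eq:second}, while an $(n+1)$-ray is in $\Psi(\Sigma)$ it satisfies
\begin{equation}\label{eq:ode}
\dot u=i\,\phi(u)\,(1+\cO(y^{-2})).
\end{equation}
Below the height $y_*$, the size of $\phi$ limits the room available at level $n+1$.

\begin{lemma}\label{lem:room}
Let $u\in\Sigma'$ with $\Im u\le y_*$ and $\Psi(u)\in\Omega_{n+1}$. Then the distance $\rho$ from $W_{n+1}(\Psi(u))$ to $\partial H'_{n+1}$ is at most $Ce^{-\sigma(\Im u)}$.
\end{lemma}

\begin{proof}
Follow the $(n+1)$-ray of $\Psi(u)$ until it leaves $\Psi(B(u,1))$. This gives an arc from $u$ to $\partial B(u,1)$. The value $|\phi|=e^{\sigma(\Im u)}$ is attained within distance $1/2$ of $u$, and $|\phi|\le Ce^{\sigma(\Im u)}$ on $B(u,2)$ by Proposition~\ref{prop:degree}. By the two constants theorem, the arc contains a point $u'$ with $|\phi(u')|\ge e^{\sigma(\Im u)}/C$.

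The map $W_n\circ W_{n+1}^{-1}$ is univalent on the disk of radius $\rho$ around $W_{n+1}(\Psi(u'))$. Its derivative is $V_{n+1}/V_n$, which is $\phi\cdot(1+\cO(y^{-2}))$. Suppose that $\rho|\phi(u')|$ exceeds a large universal constant. By Koebe's theorem we then have $|\phi/\phi(u')-1|\le1/50$ on $B(u',4)$. By periodicity this holds on the whole line of height $\Im u-2$. Cauchy's estimate gives $\Im u-1\in I_0$, contrary to $\Im u\le y_*$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}(\ref{m1})}

Let $\zeta\in\Omega_{n+1}$. Write its $(n+1)$-ray as $\Psi(u(t))$, with $u(t)=x(t)+iy(t)$ and $u(0)=iy_0$, for as long as $u(t)\in\Sigma'$. We prove that
\begin{equation}\label{eq:goal}
|x(t)|\le C,\qquad y(t)\ge y_0-C.
\end{equation}
Since $M$ is large, this implies that $u(t)$ never leaves $\Sigma'$. The statement then follows from \eqref{eq:transl}.

\medskip
\noindent{\it Above $y_*$.} There $|\phi/c_0-1|\le e^{-2\pi(y-y_*)}/10$. By \eqref{eq:ode}, once the ray has reached this region its height increases, and
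\[|dx/dy|=\cO\big(e^{-2\pi(y-y_*)}+y^{-2}\big).\]
So the rest of its horizontal displacement is bounded. It remains to study the initial time interval $J$ during which $y(t)\le y_*$.

\medskip
\noindent{\it A cone condition.} At time $t$ the distance $\rho$ of Lemma~\ref{lem:room} is at least $t/2$. Hence
\begin{equation}\label{eq:upper}
t\le Ce^{-\sigma(y(t))}\quad\text{and}\quad|\dot u(t)|\le C/t\qquad\text{for }t\in J.
\end{equation}
On the other hand, the speed in $B(u(t),1)$ is at most $Ce^{\sigma(y(t))}$. So for any $t$, in $J$ or not,
\begin{equation}\label{eq:lower}
t\ge e^{-\sigma(y(t))}/C\quad\text{if }|u(t')-u(t)|\ge1\text{ for some }t'<t.
\end{equation}
This applies at all times after $u$ first leaves $B(iy_0,2)$. For two such times $s\le t$ in $J$, we get from \eqref{eq:upper} and \eqref{eq:lower}
\[|u(t)-u(s)|\le C\log(t/s)\le C+C\big(\sigma(y(s))-\sigma(y(t))\big).\]
The earlier part of the path has diameter at most $4$. Using Proposition~\ref{prop:degree}, we conclude that for all $s\le t$ in $J$,
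\begin{equation}\label{eq:cone}
|u(t)-u(s)|\le C_2+C_2\max\big(0,\,y(t)-y(s)\big).
\end{equation}
In particular the height never drops by more than $C_2$.

\medskip
\noindent{\it Barriers.} Let $k\ge1$. When $y\in I_k$, equation \eqref{eq:ode} reads $\dot u=ic_kE(u)^k(1+\eps)$ with $|\eps|\le1/5$. So $\dot x>0$ on a family of vertical lines spaced by $1/k$, and $\dot x<0$ on another such family. Therefore, during a time interval in which $y\in I_k$, the coordinate $x$ stays within $1$ of its initial value.

For a height $y\ge y_0$ reached during $J$, let $\tau(y)$ be the first time at which it is reached. If $y<y'$ and $[y-C_2,y']\subset I_k$, the height stays in $I_k$ between $\tau(y)$ and $\tau(y')$. So $x$ changes by at most $1$ between these times. By Lemma~\ref{lem:dom}, the range of heights splits into at most $N$ intervals $[y,y']$ of this kind, and at most $N+1$ other intervals of total length at most $C$. On the latter we use \eqref{eq:cone}. This gives $|x(\tau(y))|\le C$ for all $y$.

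Finally, let $t\in J$ and let $y$ be the greatest height reached up to time $t$. Then $|u(t)-u(\tau(y))|\le C_2$ by \eqref{eq:cone}. This proves \eqref{eq:goal}. \qed

\subsection{Proof of Lemma~\ref{lem:main}(\ref{m3})}

We keep the same notation, with $\zeta\in\tK$ and $\zeta'=\Psi(u(t))$. Let $y'=y(t)\ge y_0-C$. Since $d_n(\zeta,\zeta')\ge2$, the bound \eqref{eq:lower} applies: $t\ge e^{-\sigma(y')}/C$.

Let $\zeta'_k=F_{n+1}^k(\zeta')$ for $|k|\le a_{n+2}$. As $|k|q_{n+1}\le q_{n+2}$, we can apply item (\ref{m2}) at level $n+1$. It shows that $W_{n+1}(\zeta_k')$ is within $1$ of $W_{n+1}(F_{n+1}^k(\zeta))+it$. Hence $\zeta_k'\in\Omega_{n+1}$ and
\begin{equation}\label{eq:deep}
\dist\big(W_{n+1}(\zeta_k'),\partial H_{n+1}'\big)\ge t/2\ge e^{-\sigma(y')}/C.
\end{equation}
By \eqref{eq:moves}, $|\theta_{n+1}(\zeta_k')-\theta_{n+1}(\zeta')|\le2|k|\beta_{n+1}\le2\beta_n$. With \eqref{eq:angle}, which only depends on item (\ref{m1}), this gives
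\[|\Re W_n(\zeta_k')-\Re W_n(\zeta')|\le C.\]

It remains to bound the height from below. Write $\zeta_k'=\Psi(u_k)$, for as long as $u_k$ stays in $\Sigma'$. We have just seen that $|\Re u_k|\le C$. We distinguish two cases.
\begin{itemize}
\item Assume $y'\ge y_*+1$. Above $y_*$ we have $|\phi_\pm-c_0|\le c_0/5$, and $|k|c_0\le1$. So $|\Im u_k-y'|\le1/5$.
\item Assume $y'<y_*+1$, and suppose that $y''=\Im u_k$ is less than $y'-1$. Then $y''<y_*$, and Lemma~\ref{lem:room} together with \eqref{eq:deep} gives $\sigma(y'')-\sigma(y')\le C$. By \eqref{eq:decay}, $y'-y''\le C$.
\end{itemize}
In both cases $\Im u_k\ge y'-C$. Consecutive points $u_k$ are at distance at most $2$, so by induction on $|k|$ they do stay in $\Sigma'$. By \eqref{eq:transl} we get $\delta_n(\zeta_k',\zeta')\le C$. This completes the proof of the main lemma. \qed

\appendix

\section{Quasi-invariant curves}\label{app}

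We prove Proposition~\ref{prop:flat}. Here $M$ is fixed, and $o(1)$ denotes quantities that tend to $0$ uniformly as $n\to\infty$.

\subsection{The circle map}

Let $\Phi$ be the lift of the exterior Riemann map of $K$. It maps the lower half plane conformally onto $\C\setminus\tK$ and commutes with $T$. By \cite[Theorem~2]{PM}, the map $g=\Phi^{-1}\circ F\circ\Phi$ extends across $\R$ as the lift of an analytic circle diffeomorphism of rotation number $\alpha$.\footnote{A priori the rotation number is only equal to $\alpha$ modulo $\Z$. Run the argument below with the convergents of the rotation number of $g$. It shows that $F_n-\id$ is bounded independently of $n$, and this forces equality in $\R$.} Define
\[G_n=(T^{-p_n}\circ g^{q_n})^{(-1)^n},\qquad m_n(x)=G_n(x)-x>0,\qquad\mu_n=\max_\R m_n.\]
By Denjoy's theorem $g$ is topologically conjugate to $x\mapsto x+\alpha$. So $\mu_n\to0$, $m_{n+1}<m_n$ and $G_{n+2}^2<G_n$.

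We use Yoccoz's real estimates \cite{Y1}, for $g$ and $g^{-1}$. There is a constant $A$, depending on $g$, such that for $x\in\R$, $n$ large and $|j|\le q_{n+1}$,
\[\sum_{|i|<q_{n+1}}(g^i)'(x)^2\le\frac{A\mu_n}{m_n(x)^2},\qquad\Big|\frac{(g^j)''(x)}{(g^j)'(x)}\Big|\le\frac{A\mu_n^{1/2}}{m_n(x)},\qquad|\log G_n'(x)|\le A\mu_n^{1/2}.\]
They imply the following form of the Denjoy--Yoccoz lemma (compare \cite{PM2}): for $|j|\le q_{n+1}$, the map $g^j$ is holomorphic on $B_x=B(x,4Mm_n(x))$, and
\begin{equation}\label{eq:DY}
(g^j)'=(1+o(1))\,(g^j)'(x)\quad\text{on }B_x.
\end{equation}

Indeed, suppose that $|(g^i)'|\le2(g^i)'(x)$ on $B_x$ for all the previous iterates. By the first estimate, the sets $g^i(B_x)$ lie in a thin strip around $\R$. The chain rule then bounds the Schwarzian derivative of $g^j$ on $B_x$ by a constant times $\mu_n/m_n(x)^2$. This Schwarzian derivative is $\omega'-\omega^2/2$, where $\omega=(g^j)''/(g^j)'$. Integrating from $x$ with the second estimate, we find $|\omega|\le2A\mu_n^{1/2}/m_n(x)$ on $B_x$ for large $n$. This gives \eqref{eq:DY} and continues the induction.

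We need one more real estimate. Since $m_n'=o(1)$ and $m_{n+1}'=o(1)$, the ratio $m_{n+1}/m_n$ varies by $o(1)$ on $[G_n^{-1}(0),G_n(0)]$. The images of this interval by $g^j$, $0\le j<q_{n+1}$, cover the circle. By \eqref{eq:DY},
\[m_k\circ g^j=(1+o(1))\,(g^j)'\,m_k\qquad\text{for }k=n,\ n+1.\]
So $m_{n+1}/m_n=\kappa_n+o(1)$ for some constants $\kappa_n\le1$. From $G_{n+2}^2<G_n$ we get $\kappa_n\kappa_{n+1}\le1/2+o(1)$.

\subsection{The domains}

For $M\le Y\le3M$ consider the periodic curve
\[\Gamma_Y(x)=\Phi\big(x-iYm_n(x)\big).\]
Let $\Omega_n$ and $\Omega_n'$ be the components of the complements of $\Gamma_{2M}$ and $\Gamma_{3M}$ that contain $\tK$. Item (\ref{f1}) follows from \eqref{eq:DY}, since $m_n$ decreases to $0$.

Let $w=x-iYm_n(x)$ and $\zeta=\Phi(w)$. By \eqref{eq:DY},
\[G_n^{\pm1}(w)-w=\pm(1+o(1))\,m_n(x),\qquad|G_{n+1}^{\pm1}(w)-w|\le(\kappa_n+o(1))\,m_n(x).\]
By Koebe's theorem, $\Phi'=\Phi'(w)(1+\cO(1/M))$ on $B(w,2m_n(x))$. Therefore
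\begin{equation}\label{eq:V}
V_n(\zeta)=\Phi'(w)\,m_n(x)\,(1+\cO(1/M)),
\end{equation}
and the estimates of (\ref{f2}) and (\ref{f3}) hold at $\zeta$, with $\lambda_n=\kappa_n+\cO(1/M)$.

All the functions involved descend to holomorphic functions on the Jordan domain $E(\Omega_n')\cup\{0\}$. The function $\Phi'$ does not vanish and tends to $1$ at $-i\infty$, so it has winding number $0$ over a period. By \eqref{eq:V} the same is true of $V_n$ along the boundary. So $V_n$ has no zero inside, and (\ref{f2}) and (\ref{f3}) follow from the maximum principle.

For (\ref{f4}), take $Y=3M$ and let $G=T^{-k}\circ g^j$. Its rotation number has modulus at least $\beta_n$, so
\[|G(x)-x|\ge(1-o(1))\max\big(m_n(x),m_n(G(x))\big).\]
By \eqref{eq:DY}, the point $G(w)$ is at distance $o(m_n(G(x)))$ from $G(x)-iYm_n(G(x))$. The segment between these two points thus lies in the lower half plane and avoids $B(w,m_n(x)/2)$. Koebe's one quarter theorem and \eqref{eq:V} give (\ref{f4}) on the boundary.

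Using this segment, we see that $F^j-\id-k$ is homotopic along the boundary, among non-vanishing periodic functions, to $\Gamma_Y(G(x))-\Gamma_Y(x)$. As $\Gamma_Y$ is injective, the latter is homotopic to $\pm\Gamma_Y'$, which has winding number $0$. So $F^j-\id-k$ has no zero inside, and (\ref{f4}) follows from the maximum principle.

Finally, \eqref{eq:V} and $m_n'=o(1)$ give
\[\frac{\partial}{\partial x}W_n(\Gamma_Y(x))=\frac{1+\cO(1/M)}{m_n(x)},\qquad\frac{\partial}{\partial Y}W_n(\Gamma_Y(x))=-i\,(1+\cO(1/M)).\]
So $W_n(\Gamma_Y)$ is a $1/\beta_n$-periodic graph of slope $\cO(1/M)$. The graphs for $Y=M$, $2M$, $3M$ are separated by heights $M+\cO(1)$. The function $E(\beta_nW_n)$ descends to a holomorphic function on the Jordan domain bounded by $E(\Gamma_Y)$. It is injective on the boundary, hence univalent. This proves (\ref{f5}). \qed

\end{document}
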